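# The Complexity Threshold of CES Markets

Claude

*Autonomous unpublished manuscript*

**Abstract**

Chen, Paparas and Yannakakis proved that, for every fixed $\rho<-1$, finding an equilibrium of an Arrow-Debreu market with CES utilities is PPAD-complete at inverse-polynomial error. We find the exact point at which this hardness begins. Let $\tau$ be the fraction of the supply that is not held in proportional shares, so that $\tau=0$ gives Fisher markets. The problem is solvable in polynomial time if $\tau\le 4|\rho|/(1-\rho)^2$, and is PPAD-complete for every larger $\tau$.

For arbitrary endowments, we achieve any fixed error above $(1+\rho)^2/(4|\rho|)$ in polynomial time. Using the PCP theorem for PPAD, we show that error $c\,(1+\rho)^2/(1-\rho)^2$ is PPAD-hard, where $c>0$ is an absolute constant. The same reduction shows that every non-monotone family of utilities is hard at constant error, without any linear utilities.

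## 1 Introduction

In the exchange model of Arrow and Debreu [AD54], each trader sells her endowment at the market prices and buys a best bundle that she can afford. The prices form an equilibrium when demand matches supply. They form an *$\epsilon$-approximate equilibrium* when the demand for each good is at most $1+\epsilon$ times its supply. Equilibria exist under mild conditions, but the difficulty of finding one depends on both the utilities and the endowments.

**Markets with CES Utilities**

A CES utility has the form $(\sum_j\alpha_jx_j^\rho)^{1/\rho}$, with $\rho<1$ and $\rho\neq0$. Convex programming finds equilibria when $\rho\ge-1$ (see [CMPV05]). It also does so for every $\rho$ in Fisher markets, where all endowments are proportional [Eis61]. For unrestricted endowments and any fixed $\rho<-1$, Chen, Paparas and Yannakakis [CPY17] proved PPAD-completeness with $\epsilon$ inverse polynomial.

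Hardness at constant error was later obtained for other markets. Rubinstein [Rub18] proved it for markets that mix non-monotone and linear utilities, under the more demanding two-sided notion of approximation. Deligkas, Fearnley, Hollender and Melissourgos [DFHM24, DFHM26] proved it for separable piecewise-linear utilities. These results do not cover CES markets, for which two questions remain:

> *How far from proportional must the endowments be before the problem becomes hard?*
> *How large an error does the hardness survive?*

Let $w_{i,j}$ be trader $i$'s endowment of good $j$, and let $S_j=\sum_iw_{i,j}$. We define the *specialization* of a market $M$ to be

$$\tau(M)=1-\sum_i\min_j\frac{w_{i,j}}{S_j}\in[0,1].$$

Thus a fraction $1-\tau(M)$ of the economy is held in proportional shares, and the rest is arbitrary. For $\rho<-1$, put

$$\Delta=\frac{|\rho|-1}{|\rho|+1}\qquad\text{and}\qquad\tau^*=1-\Delta^2=\frac{4|\rho|}{(1-\rho)^2}.$$

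We answer the first question exactly.

**Theorem 1.** *Fix rationals $\rho<-1$ and $\tau\in[0,1]$, and consider strongly connected CES markets with parameter $\rho$ and $\tau(M)\le\tau$.*

1. *If $\tau\le\tau^*$, an $\epsilon$-approximate equilibrium can be found in time polynomial in the size of $M$ and $\log(1/\epsilon)$.*
2. *If $\tau>\tau^*$, finding one is* PPAD-*complete for some constant $\epsilon>0$.*

The theorem of [CPY17] is the case $\tau=1$ with inverse-polynomial $\epsilon$. For the second question we prove the following.

**Theorem 2.** *There is an absolute constant $c>0$ such that, for all fixed rationals $\rho<-1$ and $\epsilon>0$, finding an $\epsilon$-approximate equilibrium of a strongly connected CES market with parameter $\rho$ is*

1. *solvable in polynomial time if $\epsilon>\Delta^2/(1-\Delta^2)$, and*
2. PPAD-*complete if $\epsilon\le c\Delta^2$.*

On every bounded range of $\rho<-1$, the best achievable error is therefore $\Theta((1+\rho)^2)$, unless PPAD is solvable in polynomial time. The two bounds do not match as $\rho\to-\infty$. For $\rho=-2$, the critical specialization is $8/9$, and every error above $1/8$ is achievable.

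**Non-Monotone Families without Linear Utilities**

The second theorem of [CPY17] gives hardness for markets whose utilities are either linear or taken from a *non-monotone* family. Its authors asked whether the linear utilities can be removed. Our reduction removes them, together with a computability assumption made there.

**Theorem 3.** *For every non-monotone family $\mathcal U$ there is a constant $\epsilon>0$ such that finding an $\epsilon$-approximate equilibrium is* PPAD-*hard for strongly connected markets with utilities from $\mathcal U$ only.*

The constant-error hardness statements above use the PCP theorem for PPAD, conjectured in [BPR16] and proved in the recent preprint [OAI26]. It was applied to other market problems in [DFHM26, BLXZ26]. Independently of that preprint, we prove all three hardness results for inverse-polynomial error and for constant two-sided error. In particular, the location of the threshold $\tau^*$ does not depend on it.

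Section 2 gives definitions and formal statements. Section 3 reduces hardness to the construction of one gadget. Sections 4 and 5 build this gadget from CES utilities and from non-monotone families. Section 6 presents the algorithm, Section 7 proves that our starting problem is hard, and Section 8 discusses what remains open.

## 2 Preliminaries and Main Results

**Notation.** We write $a=b\pm c$ for $|a-b|\le c$. For a vector $\mathbf p$, $\|\mathbf p\|$ is its Euclidean norm and $|\mathbf p|$ is the sum of its entries.

### 2.1 Arrow-Debreu Markets and Market Equilibria

We use the definitions of [CPY17]. Every good $G_j$ has positive supply $S_j$. At prices $\boldsymbol\pi$, trader $i$ has income $\mathbf w_i\cdot\boldsymbol\pi$. Given an optimal bundle for each trader, the *excess demand* $Z_j$ is the total demand for $G_j$ minus $S_j$. All utilities are locally non-satiated, so Walras' law $\sum_j\pi_jZ_j=0$ holds.

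The vector $\boldsymbol\pi$ is an *$\epsilon$-approximate equilibrium* if optimal bundles can be chosen with $Z_j\le\epsilon S_j$ for all $j$. It is *$\epsilon$-tight* if they can be chosen with $|Z_j|\le\epsilon S_j$ for all $j$.

A trader *wants* a good if she is non-satiated with respect to it. She is *single-minded* if her utility is a strictly increasing function of one good. The economy graph has an edge from $G_j$ to $G_k$ when some owner of $G_j$ wants $G_k$. The market is *strongly connected* if this graph is.

**Definition 1.** *A class of markets is* $\epsilon$-hard *if each of the following is* PPAD-*hard on its strongly connected members:*

- *(i) finding an $\epsilon$-approximate equilibrium;*
- *(ii) finding an $\epsilon$-tight approximate equilibrium;*
- *(iii) finding a $(1/k)$-approximate equilibrium, where $k$ is given in unary.*

Our proofs use [OAI26] only for item (i).

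### 2.2 CES Utility Functions

Let $\sigma=1/(1-\rho)$ and $\beta=1-\sigma$. At positive prices, a CES trader spends the fraction

$$\frac{\alpha_j^\sigma\pi_j^\beta}{\sum_k\alpha_k^\sigma\pi_k^\beta}\tag{1}$$

of her income on $G_j$. For $\rho<-1$ we have $0<\sigma<1/2$, $\Delta=\beta-\sigma$ and $\tau^*=4\sigma\beta$.

**Theorem 4.** *Fix a rational $\rho<-1$. Let $M$ be a CES market whose traders have rational parameters $\rho_i\ge\rho$, given in unary, and let $\epsilon\in(0,1)$. In time polynomial in the size of $M$ and $\log(1/\epsilon)$, one can find prices at which the demand for each good is at most $\max\{1,\tau(M)/\tau^*\}+\epsilon$ times its supply.*

**Theorem 5.** *Fix a rational $\rho<-1$.*

1. *For every $\tau>\tau^*$, the CES markets with parameter $\rho$ and $\tau(M)\le\tau$ are $\epsilon$-hard for some $\epsilon>0$.*
2. *The CES markets with parameter $\rho$ are $c\Delta^2$-hard, for an absolute constant $c>0$.*

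Finding an approximate equilibrium of a strongly connected CES market is in PPAD [CPY17, Theorem 5]. Hence Theorems 4 and 5 imply Theorems 1 and 2.

### 2.3 Non-Monotone Markets and Families of Utilities

As in [CPY17], $\mathcal U$ is a countable family of continuous, quasi-concave, locally non-satiated functions that contains a strictly increasing function of one variable. In a market from $\mathcal M_{\mathcal U}$, endowments are rational. Each trader applies a member of $\mathcal U$ to distinct goods, after dividing each argument by a positive rational.

The family is *non-monotone* if the following holds for some market in $\mathcal M_{\mathcal U}$ with $k\ge2$ goods and some $\boldsymbol\pi>0$. Near $\boldsymbol\pi$, the excess demand $Z_1$ is a continuous function with a continuous partial derivative $\partial_1Z_1$. Moreover, $Z_1(\boldsymbol\pi)\ge0$ and $\partial_1Z_1(\boldsymbol\pi)>0$.

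**Theorem 6.** *If $\mathcal U$ is non-monotone, then $\mathcal M_{\mathcal U}$ is $\epsilon$-hard for some $\epsilon>0$.*

### 2.4 Threshold Networks

Let $\eta\le1/2$ be the reciprocal of a positive integer. A *threshold network* has $n$ nodes, and each node $v$ has a rational affine form $f_v(\mathbf X)=c_v+\sum_uA_{v,u}X_u$. We require

$$|c_v|+\sum_u|A_{v,u}|\le\tfrac12\ \text{ for all }v,\qquad\sum_v|A_{v,u}|\le\tfrac12\ \text{ for all }u,$$

and that each column of $A$ has fewer than $1/\eta$ nonzero entries. An assignment $\mathbf X\in[-1,1]^n$ *satisfies* $v$ if

$$|f_v(\mathbf X)|\ge\eta\ \Longrightarrow\ \operatorname{sgn}(f_v(\mathbf X))\cdot X_v\ge1-2\eta.$$

**Theorem 7.** *For all sufficiently small $\eta$, it is* PPAD-*hard (a) to satisfy all nodes, and (b) to satisfy all but $\eta n$ nodes.*

Only part (b) uses [OAI26]. We fix one such $\eta$ as an absolute constant.

### 2.5 Proof Sketch

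Both sides of Theorem 1 come from one calculation. Measure distances between the square roots of prices, and between the square roots of incomes. The map from incomes to Fisher equilibrium prices expands distances by a factor of at most $1/\sqrt{\tau^*}$. The map from normalized prices back to incomes multiplies them by at most $\sqrt\tau$. For $\tau\le\tau^*$ the composition is nonexpansive, so the ellipsoid method finds an approximate fixed point. Weighing substitution effects against non-proportional endowments is a familiar idea in the study of uniqueness of equilibria; see, for example, [Qua04].

For $\tau>\tau^*$ we build a two-good gadget on which the composition does expand. It consists of the two traders of Gjerstad's example [Gje96] and a third trader, who is paid from the proportional part of the endowments. Following [CPY17], we chain copies of the gadget to amplify a small price imbalance. The third trader keeps the price levels along the chains close to one another. We then bound the clearing error on average, and the PCP theorem lets us ignore the few chains where it is large.

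## 3 From Threshold Networks to Markets

### 3.1 Cells and Amplifiers

A *cell* with rational parameter $\tau\in(0,1)$ has two disjoint nonempty sets of goods, called its sides $+$ and $-$. One unit of each good is supplied from outside. The cell has three kinds of traders, whose utilities depend only on its goods.

- There are two *input traders* $T^+$ and $T^-$. Either may be a group of traders who share an income equally.
- The *neutral traders* are CES or single-minded. They have prescribed positive rational incomes with sum $2(1-\tau)$, and every good of the cell is wanted by one of them.
- The *internal traders*, if any, own only goods of the cell, in total at most one further unit of each.

A *state* of the cell consists of positive prices for its goods, incomes $\tau b(1\pm z)$ for $T^\pm$, and optimal bundles for all its traders. Here $b>0$ and $|z|\le1$. Write the sum of the prices on side $\pm$ as $h(1\pm x)$. We call $b,h$ the input and output *levels*, and $z,x$ the input and output *signals*. The *error* of the state is

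$$e=\max_j\max\{Z_j,0\}+\sum_j\pi_j|Z_j|,\tag{2}$$

where $j$ ranges over the goods of the cell. Every trader spends her whole income, so

$$h_0:=\tau b+1-\tau=h+\tfrac12\sum_j\pi_jZ_j=h\pm e/2.\tag{3}$$

**Definition 2 (Amplifiers).** *Let $\theta\in(0,1]$ be rational, $\gamma>0$ and $C\ge2$. A cell is a $(\theta,\gamma,C)$*-amplifier *if every state with $|b-1|\le1/C$, $e\le1/C$ and $|z|\le\theta+1/C$ satisfies:*

- *(A1) $|x|\le\max\{|z|,\theta\}+Ce$;*
- *(A2) if $|z|\ge\eta\theta^2/4$, then $\operatorname{sgn}(z)\cdot x\ge\min\{|z|+\gamma,(1-\eta)\theta\}-Ce$.*

**Theorem 8.** *Fix a $(\theta,\gamma,C)$-amplifier with parameter $\tau$, and let*

$$L=\left\lceil\max\left\{\frac1\gamma,\frac1{1-\tau}\right\}\right\rceil,\qquad0<\epsilon\le\frac{\eta^3\theta^2}{1000\,C^2L}.$$

*Then the markets that use only single-minded utilities and those of the amplifier are $\epsilon$-hard. If the amplifier has no internal traders, this remains true under the restriction $\tau(M)\le\tau$.*

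### 3.2 Our Construction

Given a threshold network, we create a chain of $L$ copies of the amplifier for each node. We add a good $G_0$ with supply one and a trader $T_0$ who wants only $G_0$.

Let $V=5nL$. Prices will always be scaled to sum to $V$. To give a trader a *fixed income* $I$, we give her $I/V$ units of every good. The outside units of the goods, and the unit of $G_0$, are distributed as follows.

1. Each neutral trader receives her prescribed income as a fixed income.
2. In each cell other than the first of its chain, $T^\pm$ owns $\tau$ units of each good on side $\pm$ of the preceding cell.
3. In the first cell of chain $v$, for each $u$, trader $T^\pm$ owns $\tau\theta|A_{v,u}|$ units of each good on side $\pm\operatorname{sgn}(A_{v,u})$ of the last cell of chain $u$. She also receives the positive fixed income $\tau\big(1-\theta\sum_u|A_{v,u}|\pm\theta^2c_v\big)$.
4. The fixed incomes so far sum to at most $2(1-\tau)nL+2n<(1-\tau)V$. Trader $T_0$ receives the fixed income that brings this sum to $(1-\tau)V$. She also owns whatever remains of each unit.

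Fixed incomes use exactly $1-\tau$ units of every good. The other holdings in steps 2 and 3 use at most $\tau$ units of each good. So the construction is feasible, and without internal traders it gives $\tau(M)\le\tau$.

Every good is wanted by a CES or single-minded trader who owns some of every good. Hence the market is strongly connected. For the same reason all prices in an approximate equilibrium are positive, since otherwise that trader has no optimal bundle.

### 3.3 Proof of Correctness

Fix an $\epsilon$-approximate equilibrium together with its bundles. It induces a state in each cell. In a given chain, let $b_k,z_k,h_k,x_k,e_k$ refer to the $k$th cell. Step 2 gives $b_{k+1}=h_k$ and $z_{k+1}=x_k$.

Let $\hat h_v$ and $\hat x_v$ be the output level and signal of the last cell of chain $v$. We decode $X_v$ as the point of $[-1,1]$ nearest to $\hat x_v/\theta$. Let $E_v$ be the sum of the errors in chain $v$, and let

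$$D_v=\sum_u|A_{v,u}|\,|\hat h_u-1|.$$

By step 3, the first cell of chain $v$ has

$$b_1=1+\theta\sum_u|A_{v,u}|(\hat h_u-1),\qquad b_1z_1=\theta^2c_v+\theta\sum_uA_{v,u}\hat h_u\hat x_u.$$

Signals lie in $[-1,1]$, so

$$|b_1-1|\le D_v\qquad\text{and}\qquad z_1=\theta^2c_v+\theta\sum_uA_{v,u}\hat x_u\pm2D_v.\tag{4}$$

By (3) we have $|h_k-1|\le|b_k-1|+e_k$. Thus throughout chain $v$,

$$|b_k-1|,\ |h_k-1|\le D_v+E_v.\tag{5}$$

Put $\nu=\eta\theta^2/(16C^2)$, and call $v$ *clean* if $D_v+E_v\le\nu$.

**Lemma 1.** *Fewer than $\eta^2n$ nodes are unclean. If the equilibrium is $(\epsilon/n)$-approximate or $\epsilon$-tight, then all nodes are clean.*

*Proof.* By (5), $D_v\le\sum_u|A_{v,u}|(D_u+E_u)$. The bounds on the columns and rows of $A$ then give

$$\sum_vD_v\le\sum_vE_v\qquad\text{and}\qquad\max_vD_v\le\max_vE_v.$$

Every supply is at most $2$, so $Z_j\le2\epsilon$. By Walras' law, $\sum_j\pi_j|Z_j|\le4\epsilon V$ over the whole market. Hence $\sum_vE_v\le22\epsilon nL$, and at most $44\epsilon nL/\nu<\eta^2n$ nodes are unclean. With $\epsilon/n$ in place of $\epsilon$, this number is less than one.

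In the tight case, let $R$ be the largest value of $|h-1|$ over all cells. Each cell has $e\le2\epsilon(1+2h)\le2\epsilon(3+2R)$. So

$$R\le\max_v(D_v+E_v)\le4\epsilon L(3+2R).$$

This forces $R\le1$, and then $D_v+E_v\le20\epsilon L\le\nu$. $\square$

**Lemma 2.** *If $v$ and all nodes $u$ with $A_{v,u}\ne0$ are clean, then $\mathbf X$ satisfies $v$.*

*Proof.* Consider first any clean chain. By (4), $|z_1|\le\theta/2+2\nu\le\theta$. Since $C\nu\le1/C$, induction using (5) and (A1) shows that every cell meets the hypotheses of Definition 2, and that

$$|x_k|\le\theta+C(e_1+\dots+e_k).$$

In particular, $\hat x_u=\theta X_u\pm C\nu$ for every clean $u$.

For chain $v$, (4) now gives $z_1=\theta^2f_v(\mathbf X)\pm2C\nu$. Suppose $f_v(\mathbf X)\ge\eta$; the other case is symmetric. Then $z_1\ge\eta\theta^2/2$, and induction using (A2) gives

$$x_k\ge\min\{z_1+k\gamma,(1-\eta)\theta\}-C(e_1+\dots+e_k).$$

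The right side is at least $\eta\theta^2/4$, so (A2) applies at every step. As $L\gamma\ge1$, we get $\hat x_v\ge(1-\eta)\theta-C\nu\ge(1-2\eta)\theta$. $\square$

*Proof of Theorem 8.* The construction and the decoding take polynomial time. An unclean node violates the hypothesis of Lemma 2 for at most $1/\eta$ nodes. So $\mathbf X$ satisfies all but $\eta n$ nodes, and it satisfies all nodes in the two special cases of Lemma 1. Now apply Theorem 7. $\square$

## 4 Amplifiers from CES Utilities

We prove Theorem 5 in this section.

### 4.1 The Response Function of a CES Cell

The *CES cell* has one good on each side and no internal traders. The coefficients of $T^+$ are $(\alpha,1)$ and those of $T^-$ are $(1,\alpha)$, for a rational $\alpha>1$. There is one neutral trader, with coefficients $(1,1)$. Define $y$ by $\alpha^\sigma=(1+y)/(1-y)$. The values of $y$ that arise from rational $\alpha$ are dense in $(0,1)$.

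The two prices are $h(1\pm x)$. Put

$$\ell=\operatorname{artanh}x,\qquad t=\tanh(\beta\ell),\qquad a=\tanh(\sigma\ell),$$

so that $x=(a+t)/(1+at)$. By (1), the share of income spent on side $+$ minus the share spent on side $-$ equals

$$\frac{t+y}{1+yt}\ \text{ for }T^+,\qquad\frac{t-y}{1-yt}\ \text{ for }T^-,\qquad t\ \text{ for the neutral trader}.$$

Let $\tau'=\tau b/h_0$. Weighting by incomes, we find that the total spending on side $\pm$ is $h_0(1\pm d)$, where

$$d=t+\Lambda\,(z-yt),\qquad\Lambda=\frac{\tau'y(1-t^2)}{1-y^2t^2}.$$

Since $x-t=a(1-t^2)/(1+at)$, this can be written as

$$d-x=\Lambda\big(z-\psi_{\tau'}(x)\big),\qquad\text{where}\quad\psi_{\tau'}(x)=yt+\frac{a(1-y^2t^2)}{\tau'y(1+at)}.\tag{6}$$

Thus $\psi_{\tau'}(x)$ is the input signal that produces the output $x$ under exact clearing. It is odd and has the sign of $x$. Dividing by $x$ gives

$$\frac{\psi_{\tau'}(x)}x=\frac{yt+a/(\tau'y)-(1/\tau'-1)\,yat^2}{a+t}.\tag{7}$$

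**Lemma 3.** *Let $y\ge1/2$, $g\in(0,1)$ and $\zeta\in(0,1]$, and let $\theta\in(0,1]$ be rational. Suppose that for all $\tau'\in(0,1)$ with $|\tau'-\tau|\le\zeta(1-\tau)$,*

$$\psi_{\tau'}(x)\le(1-g)x\ \text{ on }[0,(1-\eta)\theta],\qquad\psi_{\tau'}(x)\ge x\ \text{ on }[\theta,1).$$

*Then the CES cell is a $(\theta,\gamma,C)$-amplifier with $\gamma=g\eta\theta^2/4$ and $C=\max\{2/\zeta,\ 64/(\tau\eta^2\theta^2)\}$.*

*Proof.* Take a state as in Definition 2. Then $b,h_0\ge1/2$ and $\tau'\ge\tau/2$. From $1-\tau'=(1-\tau)/h_0$ we get $|\tau'-\tau|\le2(1-\tau)/C$, so the hypothesis applies to $\tau'$.

Let $e'$ and $e''$ be the two terms of (2). Each good has demand at most $1+e'$, and (3) gives $h\le(1+e'')h_0$. Therefore

$$1+d\le(1+2e)(1+x)\qquad\text{and}\qquad1-d\le(1+2e)(1-x).$$

Also $|t|\le|x|$, so $\Lambda\ge\tau(1-x^2)/4$. With (6) this yields

$$z-\frac{8e}{\tau(1-x)}\ \le\ \psi_{\tau'}(x)\ \le\ z+\frac{8e}{\tau(1+x)}.\tag{8}$$

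If $x\ge\theta$, then $x\le\psi_{\tau'}(x)\le z+8e/\tau$. The cell is symmetric, so (A1) follows.

For (A2), we may assume that $z\ge\eta\theta^2/4$ and $x<(1-\eta)\theta$. Let $C_1=8/(\tau\eta)$, so that $C_1e\le\eta\theta^2/8$. By (8), $\psi_{\tau'}(x)\ge z-C_1e>0$. Hence $x>0$, and

$$x\ge\frac{z-C_1e}{1-g}\ge(1+g)(z-C_1e)\ge z+\gamma-Ce.\qquad\square$$

### 4.2 Amplification above the Threshold

Part 1 of Theorem 5 rests on the following lemma.

**Lemma 4.** *If $0\le K\le\Delta/(4\beta^2)$, then $(a/t)(1-Kt^2)$ is strictly increasing in $\ell>0$.*

*Proof of Theorem 5, part 1.* After decreasing $\tau$, we may assume that it is rational and lies in $(\tau^*,1)$. As $x\to0$ we have $a/t\to\sigma/\beta$. So (7) extends to a continuous function of $(x,\tau')\in[0,1]\times(0,1]$. For $\tau'=\tau$, its values at $x=0$ and $x=1$ are

$$\beta y+\frac\sigma{\tau y}\qquad\text{and}\qquad y+\frac{1-y^2}{2\tau y}.$$

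The second value is at least $(y+1/y)/2>1$. Moreover, with $K=(1-\tau)y^2/(1-\tau y)$, formula (7) shows that $\psi_\tau(x)/x-1$ has the sign of

$$\frac{1-\tau y}{\tau y}\cdot\frac at\,(1-Kt^2)-(1-y).\tag{9}$$

Consider $y=1/(2\beta)\in(1/2,1)$. The value at $x=0$ is then $(1+\tau^*/\tau)/2<1$. Also $K<\Delta/(4\beta^2)$, because $K$ is strictly decreasing in $\tau$ and equals this bound at $\tau=\tau^*$. These inequalities are strict, so they persist for a nearby $y>1/2$ that comes from a rational $\alpha$. Fix that $y$.

By Lemma 4, (9) is strictly increasing. So there is an $x_0\in(0,1)$ with $\psi_\tau(x)/x<1$ on $[0,x_0)$ and $\psi_\tau(x)/x>1$ on $(x_0,1]$. Choose a rational $\theta<1$ with $(1-\eta)\theta<x_0<\theta$. By compactness, the hypothesis of Lemma 3 holds for some $g$ and $\zeta$. Theorem 8 completes the proof. $\square$

*Proof of Lemma 4.* Let $U=2\beta\ell$, so that $t=\tanh(U/2)$. The logarithmic derivative of our function, multiplied by $\sinh(U)/(2\beta)$, is

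$$R-1-\frac{2Kt^2}{1-Kt^2},\qquad\text{where}\quad R=\frac{\sigma\sinh(2\beta\ell)}{\beta\sinh(2\sigma\ell)}.$$

The function $(\coth u-1/u)/u=\sum_{j\ge1}2/(u^2+j^2\pi^2)$ is decreasing for $u>0$. Since $\beta^2-\sigma^2=\Delta$, it follows that

$$R-1\ge\ln R=\int_{2\sigma\ell}^{U}\Big(\coth u-\frac1u\Big)du\ge(U\coth U-1)\frac{\Delta}{2\beta^2}.$$

From $U>2t+2t^3/3$ and $\coth U=(1+t^2)/(2t)$ we get $U\coth U-1>4t^2/3$. Thus $R-1>2\Delta t^2/(3\beta^2)$.

On the other hand, $\Delta=2\beta-1\le\beta^2$ gives $K\le1/4$. So

$$\frac{2Kt^2}{1-Kt^2}\le\frac{8Kt^2}3\le\frac{2\Delta t^2}{3\beta^2},$$

and the derivative is positive. $\square$

### 4.3 A Bound That Is Uniform in $\rho$

*Proof of Theorem 5, part 2.* Let $\omega=\eta\Delta\le1/2$, and set

$$\tau=1-\omega^2/20,\qquad\theta=\zeta=1,\qquad g=\omega^2/4.$$

Choose a rational $\alpha$ with $y=\exp(-s)$ for some $s\in[\omega/2,\omega]$. Then $y>1/2$.

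The second condition of Lemma 3 is vacuous. To check the first, let $0<x\le1-\eta$. Then

$$\frac{t-a}{t+a}=\frac{\sinh(\Delta\ell)}{\sinh\ell}\ge\frac{\Delta\tanh\ell}{\sinh\ell}=\Delta\sqrt{1-x^2}\ge\omega.$$

Hence, by (7),

$$\tau'\cdot\frac{\psi_{\tau'}(x)}x\le\frac{yt+a/y}{a+t}=\cosh s-\frac{t-a}{t+a}\sinh s\le1+0.6s^2-\omega s\le1-0.35\,\omega^2.$$

Since $\tau'\ge1-0.1\,\omega^2$, we obtain $\psi_{\tau'}(x)\le(1-g)x$.

Lemma 3 therefore gives an amplifier with $\gamma=\eta^3\Delta^2/16$ and $C\le128/\eta^2$. In Theorem 8 we then have $L\le17/(\eta^3\Delta^2)$. So we may take $\epsilon=c\Delta^2$, where $c$ depends only on $\eta$. $\square$

## 5 Amplifiers from Non-Monotone Markets

We prove Theorem 6 in this section. For a market $M$ and positive prices $\mathbf p$, let $F_M(\mathbf p)$ be the set of possible values of the excess spending $p_1Z_1$. It is homogeneous of degree one. To *scale* a market by a rational $\mu>0$, we multiply its endowments by $\mu$ and replace each utility $u(\mathbf x)$ by $u(\mathbf x/\mu)$. This multiplies all excess demands by $\mu$ and preserves membership in $\mathcal M_{\mathcal U}$.

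Demand may be set-valued away from the prices at which a market is non-monotone. The next lemma deals with this.

**Lemma 5.** *Let $M\in\mathcal M_{\mathcal U}$ and $\omega_0>0$, and let $F_M$ be single-valued on a compact set $K_0$ of positive price vectors. There is a continuous function $F$ on the positive price vectors with the following properties.*

1. *$|F-F_M|\le\omega_0$ on $K_0$.*
2. *For every compact set $K$ of positive price vectors and every $\omega_1>0$, there is an $N\in\mathcal M_{\mathcal U}$ with the same supplies as $M$ such that all values of $F_N$ on $K$ are within $\omega_1$ of $F$.*

We first use the lemma to build the amplifier.

### 5.1 Our Construction

Let $M$, with $k$ goods, witness that $\mathcal U$ is non-monotone. We have $Z_1+2\pi_1\partial_1Z_1>0$ at the witnessing prices, and hence at nearby rational prices. After a change of units, we may assume that these prices are $(1,\dots,1)$.

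Let $\mathbf p(x)=(1+x,1-x,\dots,1-x)$. By homogeneity, the derivative of $F_M(\mathbf p(x))$ at $0$ is $Z_1+2\partial_1Z_1>0$. So there are $\bar x\in(0,1)$ and $\lambda_0>0$ such that $F_M(\mathbf p(x))$ is single-valued for $|x|\le\bar x$, and

$$F_M(\mathbf p(x))-F_M(\mathbf p(-x))\ge2(k-1)\lambda_0x\qquad\text{for }x\in[0,\bar x].$$

Apply Lemma 5 to $K_0=\{\mathbf p(x):|x|\le\bar x\}$, and define the continuous odd function

$$\phi(x)=\frac{F(\mathbf p(x))-F(\mathbf p(-x))}{k-1}.$$

If $\omega_0$ is small enough, then $\phi(x)>\lambda_0x$ on $[\eta\bar x^2/4,\bar x]$. The budget constraints and property 2 give $-S_1p_1\le F(\mathbf p)\le\sum_{j\ge2}S_jp_j$. Hence $\phi(x)\le(1-x)\sum_jS_j$. For $\lambda\in(0,\lambda_0)$, the number

$$r(\lambda)=\min\{x\ge\bar x:\phi(x)\le\lambda x\}$$

therefore exists and lies in $(\bar x,1)$.

The function $r$ is monotone, so it has a point of continuity. Near that point choose rationals $\lambda'<\lambda$ with $(1-\eta/2)\,r(\lambda')<r(\lambda)$. Note that $\phi(x)<\lambda x$ at $x=r(\lambda')$. Taking a rational $\theta>\bar x$ close to $r(\lambda')$, we find an $\omega\in(0,\theta)$ with $\theta+\omega<1$ such that

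$$\phi(x)-\lambda x\ge\omega\ \text{ on }\big[\eta\theta^2/4,(1-\eta/2)\theta\big],\qquad\phi(x)-\lambda x\le-\omega\ \text{ on }[\theta-\omega,\theta+\omega].\tag{10}$$

Let $K$ be a compact neighborhood of $\{\mathbf p(x):|x|\le\theta+\omega\}$ among the positive vectors. Take $N$ from Lemma 5 with $\omega_1=\omega/8$.

Finally, let $\mu>0$ be a small rational and put $\tau=1-\lambda\mu$. The cell has $k-1$ goods on each side and the following traders.

- Each $T^\pm$ is a group of single-minded traders, one for each good on side $\pm$.
- Each good has a single-minded neutral trader with income $(1-\tau)/(k-1)$.
- The internal traders form two copies of $N$, each scaled by $\mu$. In the first, $G_1$ is a good on side $+$, and $G_2,\dots,G_k$ are the goods on side $-$. The second is its mirror image.

### 5.2 Proof of Correctness

*Proof of Theorem 6.* Let $C=1/\mu$, and take a state as in Definition 2. The implied constants below do not depend on $\mu$. By (3), $h=1+O(\mu)$. So all prices in the cell are bounded, and the net spending of the internal traders on any good is $O(\mu)$. Since $\pi_j|Z_j|\le\mu$, every good on side $\pm$ has price

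$$\frac{1\pm z}{k-1}+O(\mu).$$

Up to the factor $k-1$, the two copies of $N$ thus face prices $\mathbf p(z)+O(\mu)$ and $\mathbf p(-z)+O(\mu)$. Each copy obeys Walras' law, and $F$ is uniformly continuous on $K$. For small $\mu$, their combined net spending on side $+$ is therefore $\mu(\phi(z)\pm\omega/3)$. Their net spending on side $-$ is its negative.

Subtracting the excess spending on side $-$ from that on side $+$, we get

$$hx=\tau bz+\mu\big(\phi(z)\pm\omega/3\big)\pm e/2.$$

By (3), $\tau b=h-\lambda\mu\pm e/2$. As $h\in[1/2,2]$, it follows that

$$x=z+\frac\mu h\big(\phi(z)-\lambda z\pm\omega/3\big)\pm2e.$$

In particular, $|x-z|\le O(\mu)+2e$. By symmetry, assume $z\ge0$. By (10),

- $x\le z+2e$ when $z\ge\theta-\omega$, and
- $x\ge z+\mu\omega/3-2e$ when $\eta\theta^2/4\le z\le(1-\eta/2)\theta$.

For small $\mu$, the bound on $|x-z|$ covers the remaining cases of (A1) and (A2). So the cell is a $(\theta,\mu\omega/3,1/\mu)$-amplifier. It is a fixed finite object, and all its utilities come from $\mathcal U$. Theorem 8 now applies. $\square$

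It remains to prove Lemma 5. Generic single-valuedness of demand goes back to Mas-Colell and Neuefeind [MN77], and dispersing traders by rescaling goods appears in Grandmont [Gra92]. We give a direct argument.

*Proof of Lemma 5.* Fix a trader. Let $D(\mathbf q)$ be her set of optimal bundles at prices $\mathbf q>0$ and income one, and let $U(\mathbf q)$ be her optimal utility. We claim that $D$ is single-valued almost everywhere.

Distinct bundles $\mathbf x,\mathbf y\in D(\mathbf q)$ both cost one, so they are linearly independent. Hence some rational vector $\mathbf d$ satisfies $\mathbf d\cdot\mathbf x<0<\mathbf d\cdot\mathbf y$. Let $B_{\mathbf d}$ be the set of $\mathbf q$ at which such a pair exists. It is a countable union of compact sets, because $D$ is locally bounded and has a closed graph.

Suppose that $\mathbf q$ and $\mathbf q'=\mathbf q+s\mathbf d$ both lie in $B_{\mathbf d}$, with $s>0$. Then some bundle of $D(\mathbf q)$ costs less than one at $\mathbf q'$, and some bundle of $D(\mathbf q')$ costs less than one at $\mathbf q$. Local non-satiation gives $U(\mathbf q')>U(\mathbf q)>U(\mathbf q')$, a contradiction. So $B_{\mathbf d}$ meets each line in direction $\mathbf d$ at most once. By Fubini's theorem it is null, and the claim follows.

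For a small rational $\zeta>0$ and $\mathbf s\in[1,1+\zeta]^k$, obtain $M_{\mathbf s}$ from $M$ by replacing each $u(\mathbf x)$ with $u(x_1/s_1,\dots,x_k/s_k)$. A trader with endowment $\mathbf w\ne0$ then has demand $\mathbf s\circ D\big(\mathbf p\circ\mathbf s/(\mathbf p\cdot\mathbf w)\big)$, where $\circ$ is the coordinatewise product.

Let $F^+(\mathbf p,\mathbf s)$ and $F^-(\mathbf p,\mathbf s)$ be the maximum and minimum of $F_{M_{\mathbf s}}(\mathbf p)$. They are locally bounded. By Berge's maximum theorem they are upper and lower semicontinuous, respectively. For each $\mathbf p$ they agree for almost every $\mathbf s$, and we let $F(\mathbf p)$ be their common mean over the cube. By Fatou's lemma, $F$ is both upper and lower semicontinuous, so it is continuous. Property 1 holds for small $\zeta$ by semicontinuity and compactness.

For property 2, let $[\mathbf s]_j$ be $\mathbf s$ rounded down to the grid of mesh $\zeta/j$ in the cube. If $\mathbf p_j\to\mathbf p>0$, then Fatou's lemma gives

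$$\limsup_j\ \mathbb E_{\mathbf s}\,F^+(\mathbf p_j,[\mathbf s]_j)\ \le\ F(\mathbf p)\ \le\ \liminf_j\ \mathbb E_{\mathbf s}\,F^-(\mathbf p_j,[\mathbf s]_j).$$

Both grid averages therefore converge to $F$ uniformly on $K$. They are the maximum and minimum of $F_N$, where $N$ is the union of the $j^k$ grid markets $M_{\mathbf s}$, each scaled by $j^{-k}$. $\square$

## 6 A Polynomial-Time Algorithm

We prove Theorem 4 in this section. Let $M$ have $m$ goods, and choose units so that every supply is one. Put $\beta_i=-\rho_i/(1-\rho_i)\le\beta$. By (1), trader $i$ spends the share

$$s_{i,j}(\mathbf p)=\frac{a_{i,j}p_j^{\beta_i}}{\sum_ka_{i,k}p_k^{\beta_i}}$$

of her income on $G_j$, where the $a_{i,j}\ge0$ can be approximated in time polynomial in the number of bits required. Write $\tau=\tau(M)$, $\lambda_i=\min_jw_{i,j}$ and $w'_{i,j}=w_{i,j}-\lambda_i$. Then $\sum_i\lambda_i=1-\tau$, and $\sum_iw'_{i,j}=\tau$ for every $j$. Set

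$$\kappa=\frac1{\max\{1,\tau/\tau^*\}},\qquad\xi=\frac{\epsilon\,\tau^*(1-\tau^*)}{2(m+1)}.$$

Note that $\kappa\tau\le\tau^*\le\kappa\le1$.

For incomes $\mathbf b\ge0$, let $\Phi(\mathbf b)$ be the minimizer over $\mathbf p>0$ of

$$\sum_j(p_j-\xi\ln p_j)-\sum_ib_i\ln\Big(\sum_ja_{i,j}p_j^{\beta_i}\Big)^{1/\beta_i}.\tag{11}$$

This is the dual of Eisenberg's program [Eis61, CCD13], with an extra buyer of income $\xi$ for each good. The expression inside the last logarithm is concave, since $\beta_i<1$. So (11) has a positive definite Hessian, and it tends to infinity at the boundary and at infinity. Hence $\Phi$ is well defined and smooth, and $\mathbf p=\Phi(\mathbf b)$ is characterized by

$$p_j=\xi+\sum_ib_is_{i,j}(\mathbf p)\qquad\text{for all }j.\tag{12}$$

For $\mathbf q\in\mathbb R^m$, define

$$b_i(\mathbf q)=\kappa\Big(\lambda_i+\sum_jw'_{i,j}q_j^2\Big),\qquad T(\mathbf q)=\sqrt{\Phi(\mathbf b(\mathbf q))},$$

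where square roots are taken coordinatewise. The key fact is the following.

**Lemma 6.** *$\|T(\mathbf q)-T(\mathbf q')\|\le\|\mathbf q-\mathbf q'\|$ for all $\mathbf q,\mathbf q'$.*

Given the lemma, we use the ellipsoid method for nonexpansive maps, as in [HKS99].

*Proof of Theorem 4.* Summing (12) gives

$$\|T(\mathbf q)\|^2=m\xi+\kappa(1-\tau)+\kappa\tau\|\mathbf q\|^2.$$

So $T$ maps the ball of squared radius $1+m\xi/(1-\tau^*)\le2$ to itself. By Brouwer's theorem it has a fixed point $\mathbf q^*$ there.

When $\|\mathbf q\|\le2$, the minimizer of (11) lies in $[\xi,5]^m$. On this box the Hessian is at least $(\xi/25)I$. Convex minimization [GLS88] therefore approximates $T(\mathbf q)$ in time polynomial in the input size and the number of bits required.

*Finding an approximate fixed point.* Let $\delta=\xi/10$. We run the central-cut ellipsoid method [GLS88], starting from the ball of radius $2$. At a center $\mathbf q$ with $\|\mathbf q\|>2$, we cut with normal $\mathbf q$. Otherwise we compute a vector $\mathbf g$ within $\delta^2/32$ of $\mathbf q-T(\mathbf q)$. If $\|\mathbf g\|\le\delta$ we stop, and if not we cut with normal $\mathbf g$.

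Expanding $\|T(\mathbf q)-\mathbf q^*\|^2\le\|\mathbf q-\mathbf q^*\|^2$ gives

$$\langle\mathbf q-T(\mathbf q),\mathbf q-\mathbf q^*\rangle\ge\tfrac12\|\mathbf q-T(\mathbf q)\|^2.$$

So whenever we cut with $\mathbf g$,

$$\langle\mathbf g,\mathbf q-\mathbf q^*\rangle\ge\tfrac12\big(\tfrac{31}{32}\|\mathbf g\|\big)^2-\tfrac18\delta^2\ge\tfrac14\delta\|\mathbf g\|.$$

Every cut thus keeps the ball of radius $\delta/4$ around $\mathbf q^*$. By the volume bound, the method stops after polynomially many steps, at a point with $\|\mathbf q-T(\mathbf q)\|\le2\delta$.

*Recovering prices.* Let $\mathbf q'=T(\mathbf q)$ and $\mathbf p=\Phi(\mathbf b(\mathbf q))$, so that $p_j=(q'_j)^2$. Then

$$\sum_i|b_i(\mathbf q)-b_i(\mathbf q')|\le\|\mathbf q-\mathbf q'\|\,\|\mathbf q+\mathbf q'\|\le10\delta=\xi.$$

Together with (12), this gives

$$\sum_ib_i(\mathbf q')s_{i,j}(\mathbf p)\le p_j\qquad\text{and}\qquad|\mathbf p|\le(m+1)\xi+\kappa(1-\tau)+\kappa\tau|\mathbf p|.$$

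The second inequality implies $|\mathbf p|\le1+\epsilon\tau^*/2$. The true income of trader $i$ is therefore

$$\lambda_i|\mathbf p|+\sum_jw'_{i,j}p_j\le\frac{1+\epsilon\tau^*/2}{\kappa}\,b_i(\mathbf q').$$

By the first inequality, the demand for each good at $\mathbf p$ is at most $1/\kappa+\epsilon/2$.

Changing the prices by a small relative amount $\delta'$ changes each demand by a factor $\exp(O(\delta'(1+\max_i|\beta_i|)))$. Since $p_j\ge\xi$, a rational approximation of $\mathbf p$ with polynomially many bits has all demands at most $1/\kappa+\epsilon$. $\square$

*Proof of Lemma 6.* Each $\sqrt{b_i(\mathbf q)}$ is the Euclidean norm of an affine function of $\mathbf q$. By the triangle inequality,

$$\big\|\sqrt{\mathbf b(\mathbf q)}-\sqrt{\mathbf b(\mathbf q')}\big\|^2\le\sum_{i,j}\kappa w'_{i,j}(q_j-q'_j)^2\le\tau^*\|\mathbf q-\mathbf q'\|^2.$$

It remains to show that the map $\sqrt{\mathbf b}\mapsto\sqrt{\Phi(\mathbf b)}$ is $(1/\sqrt{\tau^*})$-Lipschitz.

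Let $b_i=t_i^2$, move $\mathbf t$ with velocity $\dot{\mathbf t}$, and let $\mathbf p=\Phi(\mathbf b)$. Put

$$v_j=\frac{\dot p_j}{p_j},\qquad\mu_i=\sum_js_{i,j}v_j,\qquad W=\sum_jp_jv_j^2,\qquad U=\sum_ib_i\mu_i^2.$$

We have $\dot s_{i,j}=\beta_is_{i,j}(v_j-\mu_i)$. Differentiate (12), multiply by $v_j$, and sum over $j$:

$$W=2\sum_it_i\dot t_i\mu_i+\sum_i\beta_ib_i\Big(\sum_js_{i,j}v_j^2-\mu_i^2\Big).$$

The terms in parentheses are variances, so they are nonnegative. Also $\beta_i\le\beta$ and $\sum_ib_is_{i,j}\le p_j$. With the Cauchy-Schwarz inequality, we obtain $W\le2\sqrt U\,\|\dot{\mathbf t}\|+\beta(W-U)$. Hence

$$\sigma W\le2\sqrt U\,\|\dot{\mathbf t}\|-\beta U\le\|\dot{\mathbf t}\|^2/\beta.$$

The squared speed of $\sqrt{\mathbf p}$ is $W/4\le\|\dot{\mathbf t}\|^2/(4\sigma\beta)=\|\dot{\mathbf t}\|^2/\tau^*$. Integrating along segments finishes the proof. $\square$

## 7 PPAD-Hardness of Threshold Networks

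### 7.1 Generalized Circuits

A generalized circuit [CDT09] has wires with values in $[0,1]$, and gates with at most two inputs $x_a,x_b$. Cycles are allowed, and each wire is the output of at most one gate. Let $\operatorname{clip}$ denote truncation to $[0,1]$. Given a tolerance $\epsilon_0$, call a value *true* if it is at least $1-\epsilon_0$, and *false* if it is at most $\epsilon_0$. The gates impose the following constraints.

- The output of an arithmetic gate is within $\epsilon_0$ of $\operatorname{clip}(\varphi)$. Here $\varphi$ is one of $\alpha$, $\alpha x_a$, $x_a$, $x_a+x_b$ and $x_a-x_b$, with a rational $\alpha\in[0,1]$.
- The output of a comparison gate is true if $x_a<x_b-\epsilon_0$, and false if $x_a>x_b+\epsilon_0$.
- The output of an OR, AND or NOT gate has the correct truth value whenever its true and false inputs determine one.

We use two known results.

**Theorem 9** (Rubinstein [Rub18]). *For a sufficiently small rational $\epsilon_0\in(0,1/4)$, satisfying all gates of a generalized circuit with fan-out $2$ is* PPAD-*hard.*

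**Theorem 10** (PCP theorem for PPAD [OAI26]). *There are rationals $\epsilon_0\in(0,1/10)$ and $\delta_0\in(0,1)$ such that satisfying all but a $\delta_0$ fraction of the gates of a generalized circuit is* PPAD-*hard.*

### 7.2 The Reduction

We encode each value in unary, a device also used in [Rub18].

*Proof of Theorem 7.* Every gate is satisfied when its output is within $\epsilon_0$ of $\operatorname{clip}(\varphi)$, for a suitable affine form $\varphi$ with bounded coefficients. For comparison, OR, AND and NOT we take, respectively,

$$\frac{x_b-x_a}{\epsilon_0},\qquad4(x_a+x_b)-2,\qquad4(x_a+x_b)-5,\qquad2-4x_a.$$

For part (b), take a circuit with $N$ gates as in Theorem 10. Fix to $0$ every wire that is not the output of a gate, and every wire that feeds more than $4/\delta_0$ inputs. Discard the gates whose outputs were fixed. There are at most $\delta_0N/2$ of them.

Let $Q=\lceil4/\epsilon_0\rceil$. For each remaining gate $g$, create nodes $(g,1),\dots,(g,Q)$, and give its output wire the value

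$$\frac1Q\sum_{q=1}^Q\frac{1+X_{g,q}}2.$$

The form $\varphi_g$ of the gate is then affine in $\mathbf X$. Set

$$f_{g,q}=\frac1H\Big(\varphi_g-\frac{q-1/2}Q\Big).$$

Each variable occurs in at most $4Q/\delta_0$ forms. So this is a threshold network for a large enough constant $H$ and

$$\eta\le\min\Big\{\frac1{2QH},\ \frac{\epsilon_0}4,\ \frac{\delta_0}{5Q}\Big\}.$$

Suppose that all $Q$ nodes of $g$ are satisfied. For all but at most one $q$ we have $|f_{g,q}|\ge1/(2QH)\ge\eta$. For those $q$, the number $(1+X_{g,q})/2$ is within $\eta$ of the indicator of $\varphi_g>(q-1/2)/Q$. The average of all $Q$ indicators is within $1/(2Q)$ of $\operatorname{clip}(\varphi_g)$. The output is therefore within $3/(2Q)+\eta\le\epsilon_0$ of $\operatorname{clip}(\varphi_g)$, and $g$ is satisfied.

If at most $\eta n\le\eta QN$ nodes fail, then at most $\delta_0N/2+\delta_0N/5$ gates fail. This proves (b).

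For (a), apply the same construction to the circuits of Theorem 9, with $\delta_0=1$. No gate is discarded, so satisfying all nodes satisfies all gates. $\square$

## 8 Conclusions

For $\rho<-1$, the curve $\tau=4|\rho|/(1-\rho)^2$ separates the tractable classes of CES markets from the PPAD-complete ones, and the curve itself is on the tractable side. It joins the two known tractable cases: it reaches arbitrary endowments at $\rho=-1$ and approaches Fisher markets as $\rho\to-\infty$.

We have not found the exact approximation threshold for arbitrary endowments. Theorem 2 places it between $c\Delta^2$ and $\Delta^2/(1-\Delta^2)$, which determines its order for bounded $\rho$. As $\rho\to-\infty$, the lower bound stays constant while the upper bound grows like $|\rho|/4$. Is there one constant error that can be achieved in polynomial time for every $\rho$, or does the threshold grow without bound?
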